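\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\providecommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}{Example}

\begin{document}
\title[A capacity dichotomy for hypoellipticity]{A capacity dichotomy for the hypoellipticity of degenerate elliptic operators}
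\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hypoellipticity, infinite degeneracy, sums of squares, logarithmic capacity}
\subjclass{35H10, 35J70, 35B65, 31A15}

\begin{abstract}
We study segments $L_c=(1-c)L+cL'$ joining two comparable second order degenerate elliptic operators with smooth coefficients. The degeneracy is arbitrary, except that the principal part is nowhere the zero form. We prove that either every $L_c$ is hypoelliptic, or the values of $c$ for which $L_c$ is hypoelliptic form a set of logarithmic capacity zero. We also determine exactly which sets occur. They include all $F_\sigma$ and all $G_\delta$ sets of capacity zero, and each of them occurs for a sum of squares $X_1^2+X_2^2+X_3^2+(1+c)X_4^2$ in $\R^3$.
\end{abstract}
\maketitle

\section{Introduction}

A linear differential operator $L$ in an open set $\Omega\subset\R^m$ is \emph{hypoelliptic} if every distribution $u$ is smooth on each open set on which $Lu$ is smooth. It is a long-standing problem to recognize this property among the degenerate elliptic operators
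\begin{equation}\label{elliptic}
L=-\diver\big(A(x)\nabla\big)+B(x)\cdot\nabla+q(x),\qquad A=A^T\ge0,
\end{equation}
with smooth real coefficients. We assume throughout that $A(x)\ne0$ for every $x$.

The finite type theory rests on H\"ormander's bracket condition \cite{Hor67} and on the Fefferman--Phong characterization of subellipticity \cite{FP83}. For infinite degeneracy the answers are partial. Fedi\u{\i} \cite{Fed71} proved that $\partial_x^2+a(x)^2\partial_y^2$ is hypoelliptic whenever $a$ vanishes only at $0$. Kusuoka and Stroock \cite{KS85} found that after adding $\partial_t^2$ one needs $x\log a(x)\to0$, for $a$ monotone in $|x|$. Morimoto \cite{Mor87} showed that the superlogarithmic estimate
\[
\norm{(\log\langle D\rangle)u}^2\le\eps\re(Lu,u)+C_\eps\norm u^2\qquad\text{for all }\eps>0
\]
is sufficient in general, and Christ \cite{Chr01} gave a more flexible criterion for sums of squares. Kohn \cite{Koh98} treated the operators $L_1(x,D_x)+g(x)L_2(y,D_y)$ with subelliptic $L_1,L_2$, and Akhunov, Korobenko and Rios \cite{AKR17} weakened subellipticity to the superlogarithmic estimate. Korobenko and Sawyer \cite{KS24} obtained criteria for a class of matrices comparable to diagonal ones. A possible general characterization, by a metric on phase space, was raised as a question in \cite{Chr00}.

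The bracket condition, subellipticity, and the conditions of Morimoto and Christ have a common feature: none is affected when one vector field in a sum of squares is multiplied by a nonzero constant. This suggests a question that comes before any classification. \emph{To what extent does the size of an operator determine whether it is hypoelliptic?}

We call two operators $L,L'$ of the form \eqref{elliptic} \emph{comparable} if
\begin{equation}\label{comparable}
C^{-1}A\le A'\le CA,\qquad |(B'-B)\cdot\xi|^2\le C\,A\xi\cdot\xi
\end{equation}
in $\Omega$, for some $C$ and all $\xi$. This is an equivalence relation. For such a pair we put
\[
L_c=(1-c)L+cL',\qquad \HH(L,L')=\{c\in[0,1]: L_c\text{ is hypoelliptic in }\Omega\}.
\]
A subset of $\mathbb C$ is \emph{polar} if it lies in the $-\infty$ set of a subharmonic function that is not identically $-\infty$. Equivalently, its outer logarithmic capacity is zero. Polar sets have Hausdorff dimension zero. We describe all the sets $\HH(L,L')$.

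\begin{thm}[Main theorem]\label{main}\leavevmode
\begin{enumerate}
\item Let $L$ and $L'$ be comparable. Then either $\HH(L,L')=[0,1]$, or $\HH(L,L')$ is polar. In the second case it has the form
\begin{equation}\label{E}
E=\big\{c\in[0,1]:\ |p_n(c)|^{1/\deg p_n}\to0\big\}
\end{equation}
for a sequence of nonconstant monic polynomials $p_n$ with all zeros in $[0,1]$.
\item Conversely, let $E$ be any set of the form \eqref{E}. There are smooth real vector fields $X_1=\partial_x,X_2,X_3,X_4$ on $\R^3$, spanning the tangent space outside a plane, such that for $c\in[0,1]$
\[
X_1^2+X_2^2+X_3^2+(1+c)X_4^2\quad\text{is hypoelliptic if and only if}\quad c\in E.
\]
\item Every polar subset of $[0,1]$ that is an $F_\sigma$ or a $G_\delta$ has the form \eqref{E}.
\end{enumerate}
\end{thm}

Part (1) assumes no a priori estimate, no sum of squares structure, and nothing about the set where $L$ degenerates. Its proof continues a local inverse of $L_c$ to complex $c$ and uses subharmonicity, in the manner of the Hartogs--Lelong theory of convergence sets \cite{Lel51}. For part (2), a partial Fourier transform produces magnetic Schr\"odinger operators, and we arrange destructive interference at prescribed values of $c$. The use of quantized Aharonov--Bohm fluxes in small holes goes back, in a related problem, to Christ and Fu \cite{CF05}.

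\subsection{Consequences}
Every polar set lies in a polar $G_\delta$ set. Theorem \ref{main} therefore identifies the sets of parameters from which hypoellipticity propagates.

\begin{coro}
Let $S\subset[0,1]$. The implication
\[
L_c\text{ is hypoelliptic for all }c\in S\quad\Longrightarrow\quad L_c\text{ is hypoelliptic for all }c\in[0,1]
\]
holds for all comparable pairs if and only if $S$ is not polar.
\end{coro}

Joining an arbitrary member of a class to a member that is not hypoelliptic gives the next statement.

\begin{coro}\label{stable}
In a comparability class, either all operators are hypoelliptic, or every operator is a $C^\infty$ limit of operators of the class that are not hypoelliptic.
\end{coro}

Thus hypoellipticity that survives small comparable perturbations survives all of them, and depends only on the size of the operator. The picture is opposite to the classical one for complex lower order terms, where $\partial_x^2+x^2\partial_y^2+i\alpha\partial_y$ \emph{fails} to be hypoelliptic only for a discrete set of $\alpha$ \cite{Gru70}.

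\begin{example}
The set $E=\mathbb Q\cap[0,1]$ is a polar $F_\sigma$. So there are vector fields for which $X_1^2+X_2^2+X_3^2+(1+c)X_4^2$, $0\le c\le1$, is hypoelliptic exactly when $c$ is rational. A dense polar $G_\delta$ gives a family that is hypoelliptic for a residual set of $c$, and is not hypoelliptic for almost every $c$. No condition that is insensitive to constant factors in the vector fields can describe these families. This includes condition (10) of \cite{Chr00}, for any definition of the metric that such factors change only by a bounded ratio.
\end{example}

Conditions on size can therefore hope to decide only which alternative of Corollary \ref{stable} holds. We do not solve that problem here.

\subsection{Outline of the paper}
Part (1) of Theorem \ref{main} is proved in Section \ref{necessity}, and part (2) in Section \ref{sufficiency}. Section \ref{reduction} reduces part (2) to Theorem \ref{main-H}, on operators in the plane. Section \ref{construction} defines the coefficients, and Section \ref{main proof} derives Theorem \ref{main-H} from two propositions, which are established in Section \ref{cells}. The Appendix contains the notation, two counting lemmas, and the potential theory, including the proof of part (3).

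\section{Proof of necessity}\label{necessity}

Let $L,L'$ be comparable. By \eqref{comparable} there is an open rectangle $\DD\subset\mathbb C$ containing $[0,1]$ on which $(1-\re c)A+(\re c)A'\ge C^{-1}A$. We define $L_c$ for $c\in\DD$ by the same formula as before.

\subsection{Local inverses}
\begin{lem}\label{inverse}
Let $x_0\in\Omega$ and $s\in\mathbb N$. There are a neighborhood $U$ of $x_0$, differential operators $P_c$ on $\R^m$ equal to $L_c$ in $U$, and operators $G_c$, such that
\[
P_cG_c=I\ \text{ on }H^{-s},\qquad G_cP_c=I\ \text{ on }H^{2-s}.
\]
For $|\sigma|\le s$, the map $c\mapsto G_c$ is bounded and holomorphic from $\DD$ to the bounded operators on $H^\sigma$.
\end{lem}

\begin{proof}
Multiply the coefficients of $L$ and $L'$ by a cutoff that has values in $[0,1]$ and equals $1$ near $x_0$. This preserves \eqref{comparable}. Put $\EE(v)=\int A\nabla v\cdot\nabla\bar v$. Since $B$ is real, \eqref{comparable} gives
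\[
\re(L_cv,v)\ge C^{-1}\EE(v)-C\norm v^2,\qquad c\in\DD .
\]
We use the Ole\u{\i}nik--Radkevich inequality (\cite{OR73}; see \cite[(1.2)]{Mor87} and \cite{AKR17}): for a smooth, compactly supported matrix $A=(a_{jk})\ge0$,
\[
\Big\|\sum_{j,k}(\partial_la_{jk})\partial_j\partial_kv\Big\|_{H^{-1}}^2\le C\big(\EE(v)+\norm v^2\big).
\]
The same bound holds with $A'$ on the left. Let $\Lambda=\langle D\rangle$. Modulo an operator of order zero, $\Lambda^\sigma L_c\Lambda^{-\sigma}-L_c$ is a sum of multipliers of order $-1$ composed with the operators just estimated. Hence there is $C_0$ such that
\begin{equation}\label{conj}
\re(\Lambda^\sigma L_c\Lambda^{-\sigma}v,v)\ge C_0^{-1}\EE(v)-C_0\norm v^2,\qquad \sigma=0,\dots,s,\quad c\in\DD .
\end{equation}
The adjoint $L_c^*$ has the same structure, so we may assume that it satisfies \eqref{conj} too.

Some $a_{jj}(x_0)$ is positive. The field $Z=\sum_ka_{jk}\partial_k$ is then nonzero at $x_0$, and $\norm{Zv}^2\le C\EE(v)$. Given $\eps>0$, choose a real $\varphi\in C_0^\infty$ with $|\varphi|\le\eps$ and $Z\varphi=1$ near $x_0$. Integration by parts gives $\int(Z\varphi)|v|^2\le C\eps(\EE(v)+\norm v^2)$. For small $\eps$, the function $V=(C_0+2)(1-Z\varphi)$ therefore satisfies
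\[
C_0^{-1}\EE(v)-C_0\norm v^2+(Vv,v)\ge\norm v^2 .
\]
It vanishes near $x_0$. Set $P_c=L_c+V$.

We now use elliptic regularization \cite{KN65}. For $\delta>0$ the operator $P_c-\delta\Delta$ is elliptic and coercive on $H^1$. So it has an inverse $G_c^\delta:H^\sigma\to H^{\sigma+2}$ for every $\sigma$, holomorphic in $c$. Since $\Lambda^\sigma V\Lambda^{-\sigma}-V$ has order $-1$, we get from \eqref{conj}
\[
\norm v_{H^\sigma}\le\norm{(P_c-\delta\Delta)v}_{H^\sigma}+C\norm v_{H^{\sigma-1}},\qquad\sigma=0,\dots,s,
\]
and the last term is absent for $\sigma=0$. By induction, $G_c^\delta$ is bounded on these spaces uniformly in $c$ and $\delta$. So is its adjoint. Duality and interpolation give uniform bounds for $|\sigma|\le s$. By Montel's theorem, $G_c^\delta$ converges weakly along a sequence $\delta\to0$ to a holomorphic family $G_c$ with the same bounds. The identities $P_cG_c^\delta=I+\delta\Delta G_c^\delta$ and $G_c^\delta P_c=I+\delta G_c^\delta\Delta$ pass to the limit.
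\end{proof}

\subsection{Proof of part (1) of Theorem \ref{main}}
For each $s$, cover $\Omega$ by countably many neighborhoods $U$ from Lemma \ref{inverse}. For each $U$, choose countably many triples $\phi,\chi,\psi\in C_0^\infty(U)$ with
\[
\chi=1\text{ and }\psi=0\text{ near }\supp\phi,\qquad\psi=1\text{ near }\supp\nabla\chi .
\]
We choose them so that, for every point of $U$, there are triples with $\phi=1$ near that point and $\supp\chi$ arbitrarily small. Number all the resulting choices of $(s,U,\phi,\chi,\psi)$ by $i=1,2,\dots$. Let $\Pi_k$ be the Fourier projection to $2^k\le|\xi|<2^{k+1}$, and put
\[
g_{i,k}(c)=\frac1k\log\norm{\Pi_k\phi G_c\psi}_{H^{-s}\to H^{-s}},\qquad k\ge1 .
\]
These functions are subharmonic in $\DD$ (possibly $\equiv-\infty$), their exponentials are continuous, and $g_{i,k}\le C_i$. By the closed graph theorem, $g_{i,k}(c)\to-\infty$ as $k\to\infty$ exactly when $\phi G_c\psi$ maps $H^{-s}$ into $C^\infty$. We claim that
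\begin{equation}\label{criterion}
L_c\text{ is hypoelliptic}\iff\lim_{k\to\infty}g_{i,k}(c)=-\infty\ \text{ for every }i .
\end{equation}
The forward implication holds because $L_cG_c\psi f=0$ near $\supp\phi$. For the converse, let $L_cu$ be smooth near $x_0$. Take any $s$ so large that $u\in H^{2-s}$ near $x_0$, and a triple with $\phi=1$ near $x_0$ and $\supp\chi$ small. Then
\begin{equation}\label{representation}
\phi u=\phi G_c(\chi L_cu)+\phi G_c\psi[L_c,\chi]u\in H^s .
\end{equation}
As $x_0$ and $s$ are arbitrary, this proves \eqref{criterion}.

Arrange the functions $g_{i,k}-C_i-i$ in a single sequence $g_n\le0$. Then \eqref{criterion} says that $\HH(L,L')=\{c\in[0,1]:g_n(c)\to-\infty\}$. Lemma \ref{subharmonic} in the Appendix completes the proof. \qed

\begin{rem}
Formula \eqref{representation} also shows that there is no loss of derivatives in the sense of \cite{AKR17}. If $c\in\HH(L,L')$ and $L_cu\in H^\sigma$ near a point, then $u\in H^\sigma$ near that point.
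\end{rem}

\section{Proof of sufficiency}\label{sufficiency}

\subsection{Reduction to operators in the plane}\label{reduction}
In coordinates $(x,y,t)$ the vector fields will be
\[
X_1=\partial_x,\qquad X_2=\partial_y-a(x,y)\partial_t,\qquad X_3=\beta_0(x,y)\partial_t,\qquad X_4=\beta_1(x,y)\partial_t .
\]
Let $L_c=-X_1^2-X_2^2-X_3^2-(1+c)X_4^2$. Then $L_c(e^{i\tau t}u(x,y))=e^{i\tau t}H_\tau u$, where
\[
H_\tau=-\partial_x^2+(D_y-\tau a)^2+\tau^2\big(\beta_0^2+(1+c)\beta_1^2\big).
\]
For fixed $x$ and $f\in H^1(\R_y)$, put
\[
h_x(f)=\int|(D_y-\tau a)f|^2+\tau^2\big(\beta_0^2+(1+c)\beta_1^2\big)|f|^2\,dy .
\]

\begin{thm}\label{main-H}
Let $E$ be given by \eqref{E}. There are real functions $a,\beta_0,\beta_1\in C^\infty(\R^2)$, bounded with all derivatives, with $\beta_0>0$ for $y\ne0$, such that the following hold for $c\in[0,1]$.
\begin{enumerate}
\item[(i)] As $\tau\to\infty$, uniformly in $x$ and $f$,
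\[
\norm f^2\le Ch_x(f),\qquad(\log\tau)^2\norm{af}^2\le o(1)\,h_x(f).
\]
\item[(ii)] Let $c\in E$ and $r,k>0$. For all large $\tau$ and all $x_0$, every solution of $H_\tau u=0$ in $H^1((x_0-r,x_0+r)\times\R)$ satisfies
\[
\norm{u(x_0)}\le\tau^{-k}\sup_{|x-x_0|<r}\norm{u(x)} .
\]
\item[(iii)] Let $c\notin E$. There is $k$ such that, for arbitrarily large $\tau$, the equation $H_\tau u=0$ has a solution in $(-1,1)^2$ with
\[
0<\norm u_{L^2((-1,1)^2)}\le\tau^k\norm u_{L^2((-1/2,1/2)^2)}<\infty .
\]
\end{enumerate}
\end{thm}

\begin{prop}
Theorem \ref{main-H} implies part (2) of Theorem \ref{main}.
\end{prop}

\begin{proof}
Suppose that $L_c$ is hypoelliptic. By the closed graph theorem, solutions of $L_cv=0$ in $L^2((-1,1)^3)$ satisfy $\norm{\partial_t^jv}_{L^2((-1/2,1/2)^3)}\le C_j\norm v_{L^2((-1,1)^3)}$ for every $j$. Taking $v=e^{i\tau t}u$, we see from (iii) that $c\in E$.

Now let $c\in E$. The operator $L_c$ is elliptic for $y\ne0$ and invariant under translations in $t$. So it suffices to consider a distribution $u$ with $L_cu$ smooth near a point $(x_0,0,0)$. Near that point $u$ is smooth for $y\ne0$. Also, its wave front set avoids the covectors with $\tau=0$, since $L_c$ is elliptic there. Let $v$ be $u$ multiplied by a small cutoff equal to $1$ near the point. For some $r>0$, a partition of unity gives
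\[
L_cv=f_0+f_1+f_++f_-,
\]
where $f_0\in C_0^\infty$, $f_1$ is supported in $|x-x_0|\ge2r$, and $f_\pm$ is supported in $\pm t\ge2r$.

These distributions and $v$ have compact support, and their Fourier transforms decay rapidly in a conic neighborhood of $\tau=0$. Hence their partial Fourier transforms in $t$, written $\hat v(\tau)$ and so on, grow at most polynomially in $H^2(\R^2)$. By (i), $H_\tau$ has an inverse $G_\tau$, uniformly bounded on $L^2(\R^2)$, for large $\tau$. Thus
\[
\hat v=G_\tau\hat f_0+G_\tau\hat f_1+G_\tau\hat f_++G_\tau\hat f_- .
\]
The first term decays rapidly in $L^2(\R^2)$. By (ii), the second decays rapidly in $L^2(\{|x-x_0|<r\})$.

For the last two terms we move the contour. Fix $k$. If $\tau\ge\tau_*(k)$ and $|\nu|\le k\log\tau$, then (i) gives
\[
\re(H_{\tau+i\nu}w,w)=(H_\tau w,w)-\nu^2\int\big(a^2+\beta_0^2+(1+c)\beta_1^2\big)|w|^2\ge\tfrac12(H_\tau w,w).
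\]
So $G_{\tau+i\nu}$ is holomorphic and bounded in this region. For $|t|\le r$ and $\pm\nu\le0$, the Paley--Wiener estimate gives
\[
\norm{e^{it(\tau+i\nu)}\hat f_\pm(\tau+i\nu)}\le C\tau^{k_0}e^{-r|\nu|},
\]
with $k_0$ independent of $k$. Pair $\int_{\tau_*}^\infty e^{it\tau}G_\tau\hat f_\pm\,d\tau$ with a test function in $|t|<r$, and move the path to a vertical segment followed by the curve $\nu=\mp k\log\tau$. On that curve the integrand is $O(\tau^{k_0-rk})$.

Negative $\tau$ are handled by complex conjugation, and bounded $\tau$ contribute a function smooth in $t$. As $k$ is arbitrary, all derivatives $\partial_t^jv$ belong to $L^2$ in a fixed neighborhood of $(x_0,0,0)$. Since the wave front set of $v$ avoids $\tau=0$, the distribution $v$ is smooth there.
\end{proof}

\subsection{The coefficients}\label{construction}
We start from $a=\beta_1=0$ and $\beta_0=\beta(y):=\exp(-|y|^{-1/8})$, and change these functions in thin horizontal strips $S_n$ that accumulate at $y=0$. Each strip has a frequency $\lambda$ and contains two kinds of obstacle. \emph{Filters} stop the frequencies that are not close to a multiple of $\lambda$. \emph{Cells} stop the remaining ones if $p_n(c)$ is very small, and otherwise let $\lambda$ pass.

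First we repeat the polynomials. The set $\{c\in[0,1]:|p_n(c)|\ge e^{-n\deg p_n}\}$ has finitely many components. List $p_n$ once for each component $T$, or once with $T=\emptyset$ if there is none. Renumber the resulting pairs as $(p_n,T_n)$, and put
\[
s_n(c)=\frac1{\deg p_n}\log\frac1{|p_n(c)|}\in[0,\infty].
\]
If $c\in E$, then $s_n(c)\to\infty$. If $c\notin E$, there is an infinite set of $n$ on which $c\in T_n$ and $s_n(c)$ is bounded.

Fix $n$, which we usually omit from the notation. Write $p(c)=\prod_{j=1}^d(c-c_j)$, and choose signs $\varsigma_j=\pm1$ with $\varsigma_j(c-c_j)<0$ for $c\in T$. We describe the strip in rescaled variables $(\sx,\sy)$.

\subsubsection{Cells}
Fix, independently of $n$, a function $0\le w\in C_0^\infty(0,1)$ with $\int w^2=1$. Given an integer $M\ge200$, put $\gamma=M^{-2d}$ and $R=M^{4d}$. Lemma \ref{diophantine} in the Appendix gives $\omega\in[1,2]^d$ such that, with $\bar\omega=\sum\omega_j$,
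\begin{equation}\label{D}
|\sigma\cdot\omega-k\bar\omega|\ge\gamma
\end{equation}
for all integers $k\ge1$ and all $\sigma\in\Z^d$ that have a zero entry and satisfy $\sum|\sigma_j|\le3Md$.

A \emph{cell of level $M$} is the interval $[-4R,4R]$, or a translate of it, carrying two functions that are even in $\sx$. The first, $\sa(\sx)$, is smooth and equals $\bar\omega$ on $[0,R]$. It decreases monotonically by $\omega_j$ on $[R+j-1,R+j]$ for $j=1,\dots,d$, and vanishes on $[R+d,4R]$. We call these $d$ unit intervals and their mirror images \emph{zones}. The second function is
\[
V_c(\sx,\sy)=\sum_{j=1}^dw_j(\sx)^2\Big(2+c+c_j+\tfrac12\varsigma_j(c-c_j)\cos\omega_j\sy\Big),
\]
where $w_j(\sx)=w(|\sx|-R-j+1)$. Note that
\[
V_c=V_{-1}+(1+c)\sfb_1^2,\qquad V_{-1}\ge0,\qquad\sfb_1=\sum_jw_j\big(1+\tfrac12\varsigma_j\cos\omega_j\sy\big)^{1/2}.
\]

Place $n$ cells, of levels $M_i=200\lceil n/i\rceil$ for $i=1,\dots,n$, side by side so that they fill an interval $[0,\ell]$. Extend $\sa,V_c,\sfb_1$ to be even and $2\ell$-periodic in $\sx$. Comparison with integrals shows that
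\begin{equation}\label{levels}
\sum_{i=1}^n\log M_i\le Cn,\qquad\sum_{i=1}^n\min(s,M_i)\ge n\log\min(s,n)\quad\text{for }s\ge1 .
\end{equation}
For a large integer $W$, put
\[
\eps=nd/\ell<1,\qquad\sfb_0=\big(V_{-1}+\eps^2+\sy^2/W^2\big)^{1/2}.
\]

\subsubsection{Filters}
For a large number $K$, put
\[
\lambda=e^{\eps K},\qquad\tau_n=e^{K^{1/3}},\qquad N=\lceil\lambda/\tau_n\rceil,\qquad Q=n^2d .
\]
Lemma \ref{bias} in the Appendix gives integers $m_1,\dots,m_J\in[1,N]$, with $J\le C\log N$, such that
\begin{equation}\label{B}
\dist(\theta,\Z)\ge\tfrac1N\quad\Longrightarrow\quad\dist(m_i\theta,\Z)\ge\tfrac1{20}\ \text{ for at least }J/10\text{ indices }i .
\end{equation}
Cut the set $\{\dist(\sx,2\ell\Z)\le1\}$ into vertical \emph{columns} of width $1/Q$. From left to right, assign to them the numbers $m_1,\dots,m_J$, repeated periodically. Cut the part $|\sy|\le4W$ of each column into squares of side $1/Q$. The \emph{poles} of the square with center $(\sx_*,\sy_*)$ are the two points $(\sx_*\pm\frac1{4Q},\sy_*)$.

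Let $0<\rho<\frac1{100Q}$. Choose a smooth $\psi_1$ equal to $1$ for $|\sx|\le\frac1{4Q}-\frac\rho2$ and to $0$ for $|\sx|\ge\frac1{4Q}+\frac\rho2$. Choose $\psi_2\in C_0^\infty(-\frac\rho2,\frac\rho2)$ with $\int\psi_2=1$. In a square whose column carries the number $m_i$, set
\[
\alpha(\sx,\sy)=2\pi m_i\,\psi_1(\sx-\sx_*)\psi_2(\sy-\sy_*),
\]
and set $\alpha=0$ outside the squares. The magnetic field $\partial_\sx\alpha$ is supported in the discs of radius $\rho$ about the poles, and has flux $\pm2\pi m_i$ in each.

\subsubsection{The strips}
Let $\zeta(\sx,\sy)$ be smooth with values in $[0,1]$, and even and $2\ell$-periodic in $\sx$. We require $\zeta=1$ for $|\sy|\ge3W$ and within distance $2\rho$ of the poles. We require $\zeta=0$ at the points with $|\sy|\le2W$ whose distance from the poles is at least $3\rho$. Let $0\le\chi\in C_0^\infty(-5W,5W)$ equal $1$ on $[-4W,4W]$. Now put
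\[
\sx=Kx,\qquad\sy=Ky-10W,\qquad S_n=\{|\sy|<5W\},
\]
and define in $S_n$
\[
a=\frac K\lambda\big(\chi(\sy)\sa+\alpha\big),\qquad\beta_0=\beta(y)\zeta+\frac K\lambda\chi(\sy)\sfb_0,\qquad\beta_1=\frac K\lambda\chi(\sy)\sfb_1 .
\]
With $\theta=\tau/\lambda$ we then have, for $|\sy|\le4W$,
\begin{equation}\label{rescaled}
K^{-2}H_\tau=-\partial_\sx^2+(D_\sy-\theta\sa-\theta\alpha)^2+\theta^2\big(V_c+\eps^2+\sy^2/W^2\big)+Y .
\end{equation}
Here $Y\ge0$ is smooth, even and $2\ell$-periodic in $\sx$, and vanishes where $\zeta=0$.

The order of the choices matters. The cells and $Q$ come first. Next, $W$ is taken large and $\rho$ small, as required by Propositions \ref{opaque} and \ref{transparent} below. Last, $K=K_n$ is taken so large that:
\begin{enumerate}
\item[(K1)] $K_n\ge K_{n-1}^3$ and $K_n^{1/3}\ge100W$. Hence $S_n\subset\{K_n^{-1}<y<K_n^{-2/3}\}$, and the strips are disjoint.
\item[(K2)] On $S_n$, the $C^n$ norms of $a$, $\beta_0-\beta$ and $\beta_1$ are at most $2^{-n}$, and $|a|\log\lambda\le1/n$.
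\item[(K3)] $\beta_0\ge\tau_n^{-1/2}$ on the earlier strips.
\item[(K4)] $K\ge8n\ell+Q$, $\log\lambda\ge n$, and $4d/\gamma\le N\le\lambda$ for each of the $n$ cells.
\end{enumerate}
Condition (K2) can be met because $\beta$ is flat at $0$, while $1/\lambda$ and $N/\lambda$ decay faster than any power of $K$. We are free to increase $K$ further in terms of the data chosen before it. By (K2) the coefficients are smooth on $\R^2$ and bounded with all derivatives. Clearly $\beta_0>0$ for $y\ne0$.

\subsection{Proof of Theorem \ref{main-H}}\label{main proof}
For a solution of $H_\tau u=0$ in a vertical strip, the function $F(x)=\norm{u(x)}^2$ is convex, because
\begin{equation}\label{convex}
F''(x)=2\norm{\partial_xu(x)}^2+2h_x(u(x)).
\end{equation}
We use the same notation in the rescaled variables. Two facts about the cells are needed; their proofs are in Section \ref{cells}.

\begin{prop}[Upper bound]\label{opaque}
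Let $W$ be large in terms of $n$ and the cells. Let $\tau_n\le\tau\le\tau_{n+1}$, and let $|\theta-k|<1/N$ for an integer $1\le k\le n$. Then every $H^1$ solution of $H_\tau u=0$ in the vertical strip over a cell of level $M$ satisfies
\[
\min F\le Ce^{-2d\min(s_n(c),M)}\max F,
\]
where the extrema are taken over the cell.
\end{prop}

\begin{prop}[Lower bound]\label{transparent}
Let $W$ be large and $\rho$ small in terms of $n$, $T$ and the cells. Let $c\in T$, and let $Y$ be any function with the properties listed after \eqref{rescaled}. Then the equation
\[
H^\sharp u:=\big(-\partial_\sx^2+(D_\sy-\sa)^2+V_c+\eps^2+\sy^2/W^2+Y\big)u=0
\]
has a nonzero solution in $|\sy|<4W$, with zero boundary values, such that
\[
u(\sx+2\ell,\sy)=e^{2\kappa}u(\sx,\sy),\qquad0\le\kappa\le Cnd\,(1+s_n(c)).
\]
\end{prop}

In Steps 1--5, the index $n$ is determined by $\tau_n\le\tau<\tau_{n+1}$, so $n\to\infty$ as $\tau\to\infty$.

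\smallskip\noindent\emph{Step 1. Only the strip $S_n$ matters.}
Let $\delta=\min((\log\tau)^{-2},K^{-2})$. By (K1), the later strips lie in $|y|\le\delta$. Also $\delta\ge(\log\tau)^{-6}\ge\tau^{-1/2}$, and $\beta(y)\ge\tau^{-1/2}$ for $|y|\ge\delta$. Together with (K3), this shows that $\tau^2\beta_0^2\ge\tau\ge\delta^{-2}$, except where $|y|\le\delta$ or $|\sy|\le3W$. Use $|\partial_y|f||\le|(D_y-\tau a)f|$ and the Poincar\'e inequality on $[-2\delta,\delta]$ to obtain
\begin{equation}\label{wall}
\int_{|\sy|\ge3W}|f|^2\,dy\le C\delta^2h_x(f).
\end{equation}
In the rescaled variables the constant becomes $CK^2\delta^2\le CK^{-2}$. In the remaining region,
\begin{equation}\label{floor}
\tau\beta_0\ge\theta K\eps=\theta\log\lambda\qquad\text{for }|\sy|\le4W .
\end{equation}

\smallskip\noindent\emph{Step 2. Proof of (i).}
The Poincar\'e inequality on $[-2,1]$ gives $\norm f^2\le Ch_x(f)$. In the second estimate of (i), the region $|\sy|\ge3W$ is covered by \eqref{wall}. Consider $|\sy|\le3W$. If $\tau\le\lambda^2$, then $|a|\log\tau\le2/n$ by (K2). If $\tau\ge\lambda^2$, then $\tau^2\beta_0^2\ge\theta^2\ge\tau$ by \eqref{floor}. Either case gives the estimate.

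\smallskip
For (ii), fix $c\in E$ and $r>0$. By convexity, $F$ is nondecreasing as one moves away from $x_0$ on at least one side. The argument is the same on both sides, so assume that $F$ is nondecreasing on $[x_0,x_0+r)$. For large $n$, this interval contains at least $Kr/(4\ell)$ consecutive full periods. Recall that $ndK/\ell=\log\lambda$. There are three cases.

\smallskip\noindent\emph{Step 3. The case $\theta\ge n$.}
By (K4), $\theta\log\lambda\ge\frac n2(\log\lambda+\log\theta)=\frac n2\log\tau$. Hence \eqref{convex}, \eqref{wall} and \eqref{floor} give
\[
F''\ge C^{-1}\min(n,\log\tau)^2(\log\tau)^2F .
\]
Comparison with a hyperbolic cosine gives the bound in (ii). In the other two cases $\theta<n$, so that $\tau\le\lambda^2$.

\smallskip\noindent\emph{Step 4. The case $\theta<n$ and $\dist(\theta,\Z)\ge1/N$.}
We work in the rescaled variables. Call a column \emph{good} if its number $m_i$ satisfies $\dist(m_i\theta,\Z)\ge1/20$. Let $\Sigma$ be a square of a good column. Let $O\subset\Sigma$ be the annulus with radii $\frac1{16Q}$ and $\frac1{8Q}$ about one of its poles. Write $\widetilde\nabla=(\partial_\sx,\partial_\sy-i\theta\sa-i\theta\alpha)$.

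Each circle of $O$ encloses the flux $\pm2\pi\theta m_i$. Fourier series on these circles, as in \cite{LW99}, give $Q^2\int_O|u|^2\le C\int_O|\widetilde\nabla u|^2$. Since $|\nabla|u||\le|\widetilde\nabla u|$, the Poincar\'e inequality extends this bound from $O$ to $\Sigma$. Sum over the squares and use \eqref{wall} for $|\sy|\ge4W$. For a good column over $[\sx_1,\sx_1+1/Q]$ we get
\[
\int_{\sx_1}^{\sx_1+1/Q}F''\ge C^{-1}Q^2\int_{\sx_1}^{\sx_1+1/Q}F .
\]
As $F$ is convex and nondecreasing, this implies $F(\sx_1+2/Q)\ge(1+C^{-1})F(\sx_1)$.

Our interval contains at least $QKr/(2\ell)=\frac12rn\log\lambda$ consecutive columns. For large $n$ this exceeds $2J$, so by \eqref{B} at least one twentieth of them are good. Using every second good column, we obtain $F(x_0)\le\lambda^{-rn/C}\sup F$.

\smallskip\noindent\emph{Step 5. The case $\theta<n$ and $\dist(\theta,\Z)<1/N$.}
Since $\theta\ge\tau_n/\lambda\ge1/N$, the integer nearest to $\theta$ lies between $1$ and $n$. So Proposition \ref{opaque} applies to every cell. Put $s=\min(s_n(c),n)$, which tends to infinity because $c\in E$. By \eqref{levels}, for large $n$ the function $F$ grows across each half period by a factor of at least $C^{-n}e^{2nd\log s}\ge e^{nd\log s}$. Hence $F(x_0)\le\lambda^{-(r/2)\log s}\sup F$. This completes the proof of (ii).

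\smallskip\noindent\emph{Step 6. Proof of (iii).}
Let $c\in T_n$ and $\tau=\lambda$, so that $\theta=1$. Take $u$ from Proposition \ref{transparent}, with $Y$ as in \eqref{rescaled}, and extend it by zero. Write $\norm{\cdot}_{(r)}$ for the $L^2$ norm over $|x|<r$ in the original variables, and normalize $\norm u_{(1/2)}=1$. Since $\kappa K/\ell\le C(1+s_n(c))\log\lambda$, we have
\begin{equation}\label{growth}
\norm u_{(2)}\le\lambda^{C(1+s_n(c))}.
\end{equation}

We must restore $\alpha$. Outside the $\rho$-discs about the poles, the form $\alpha\,d\sy$ is closed and has periods in $2\pi\Z$. So there is a smooth function $\Gamma$ there with $|\Gamma|=1$ and $d\Gamma=i\Gamma\alpha\,d\sy$. It satisfies $K^{-2}H_\lambda\Gamma=\Gamma H^\sharp$ in $|\sy|<4W$. Choose a periodic cutoff $\vartheta(\sx,\sy)$, independent of $K$, that vanishes near the closed $\rho$-discs and for $|\sy|\ge\frac72W$. We can arrange that $\supp(1-\vartheta)$ has positive distance from $\{\zeta\ne1\}$. Put $\tilde u=\Gamma\vartheta u$.

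Where $\zeta=1$, the potential of $H^\sharp$ is at least $\lambda^2\beta^2K^{-2}\ge\lambda K^{-2}$. For a real cutoff $\varphi$ supported there, pairing $H^\sharp u=0$ with $\varphi^2u$ gives, in the rescaled variables,
\[
\norm{\partial_\sx(\varphi u)}^2+\norm{(D_\sy-\sa)(\varphi u)}^2+\lambda K^{-2}\norm{\varphi u}^2\le\norm{u\nabla\varphi}^2 .
\]
Apply this to $2n+3$ nested cutoffs, supported in $|\sx|<2K$ and equal to $1$ on $\supp(1-\vartheta)\cap\{|\sx|\le K\}$. Their gradients can be bounded independently of $K$. Since $\lambda=e^{\eps K}$, we get for large $K$, uniformly in $c\in T_n$,
\begin{equation}\label{error}
\norm{H_\lambda\tilde u}_{(1)}+\norm{(1-\vartheta)u}_{(1)}\le\lambda^{-n}\norm u_{(2)} .
\end{equation}

The function $\tilde u-H_\lambda^{-1}(\mathbf 1_{|x|<1}H_\lambda\tilde u)$ is an exact solution for $|x|<1$, and $H_\lambda^{-1}$ is uniformly bounded by (i). If $c\notin E$, let $n\to\infty$ with $c\in T_n$ and $s_n(c)$ bounded. By \eqref{growth}, the right side of \eqref{error} tends to $0$. So this solution has norm at least $\frac12$ on $(-\frac12,\frac12)^2$, and at most a fixed power of $\lambda$ on $(-1,1)^2$. \qed

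\section{Cells}\label{cells}

Only rescaled variables occur in this section, so we write them as $x,y$. Here $\hat u(x,\eta)$ is the unitary Fourier transform in $y$. For a constant $v\ge0$, put
\[
\mathsf H_{\theta,v}=-\partial_x^2+(D_y-\theta\sa)^2+\theta^2V_c+v .
\]

\subsection{The upper bound}
A solution can reach the center of a cell only if its frequency $\eta$ changes from about $0$ to about $\theta\bar\omega$. The $j$-th cosine in $V_c$ changes $\eta$ by $\pm\omega_j$, with amplitude proportional to $c-c_j$. Condition \eqref{D} forces every cosine to be used, and this produces the factor $p(c)$.

\begin{lem}\label{model}
Consider a cell of level $M$ centered at $0$, and let $I=(-3R-d,3R+d)$. Let $|\theta-k|\le\gamma/(4d)$ for an integer $k\ge1$. If $u\in H^1(I\times\R)$ and $\mathsf H_{\theta,v}u=0$, then
\[
\norm{u(0)}\le\big(|p(c)|+5e^{-Md}\big)\max_{x\in\partial I}\norm{u(x)} .
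\]
\end{lem}

\begin{proof}
Normalize the maximum to be $1$. By convexity, $\norm{u(x)}\le1$ on $I$. Let $\Pi_0$ and $\Pi_1$ be the projections to $|\eta|<\gamma/4$ and to $|\eta-\theta\bar\omega|<\gamma/4$. Put $x_*=2R+d$. Within distance $R$ of $0$ and of $\pm x_*$, the function $\sa$ is constant and $\partial_x^2\hat u=((\eta-\theta\sa)^2+v)\hat u$. Since $\gamma R/4\ge Md$, solving this equation gives
\begin{equation}\label{projections}
\norm{(1-\Pi_1)u(0)}\le2e^{-Md},\qquad\norm{(1-\Pi_0)u(\pm x_*)}\le2e^{-Md}.
\end{equation}

For $z$ in the unit polydisc of $\mathbb C^d$, replace $V_c$ by
\[
\sum_j(2+c+c_j)w_j(x)^2(1+z_j\cos\omega_jy).
\]
The actual potential corresponds to a point $z$ with $|z_j|\le|c-c_j|/4\le1/4$. For every $z$ the real part is nonnegative, so the Dirichlet problem in $|x|<x_*$ is uniquely solvable. Let $P(z)$ send the boundary values $(f_+,f_-)$ to the trace of the solution at $x=0$. The squared norm of the solution is still convex in $x$, and so $\norm{P(z)(f_+,f_-)}\le\max\norm{f_\pm}$. As $P$ is holomorphic, Cauchy's inequalities give
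\[
P(z)=\sum_\nu P_\nu z^\nu,\qquad\norm{P_\nu}\le1 .
\]

At $z=0$ the problem is invariant under translations in $y$. In the Neumann series about $z=0$, each term of $P_\nu$ contains exactly $\nu_j$ factors $\cos\omega_jy$. Thus $P_\nu$ shifts the Fourier support only by amounts $\sigma\cdot\omega$, with $\sigma\in\Z^d$ and $|\sigma_j|\le\nu_j$. If $\Pi_1P_\nu\Pi_0\ne0$, then one such $\sigma$ satisfies $|\sigma\cdot\omega-\theta\bar\omega|<\gamma/2$, and hence $|\sigma\cdot\omega-k\bar\omega|<\gamma$. By \eqref{D}, either all $\nu_j\ge1$, or $|\nu|>3Md$. For the actual value of $z$ it follows that
\[
\norm{\Pi_1P(z)\Pi_0}\le\prod_j\frac{|z_j|}{1-|z_j|}+\sum_{|\nu|>3Md}4^{-|\nu|}\le|p(c)|+2^{d-3Md}\le|p(c)|+e^{-Md}.
\]
Since $u(0)=P(z)(u(x_*),u(-x_*))$, this and \eqref{projections} prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{opaque}]
Center the cell at $0$, and let $\mathsf H=K^{-2}H_\tau$. The interval $I$ meets no column. By \eqref{rescaled}, on $I\times[-2W,2W]$ the operator $\mathsf H$ is $\mathsf H_{\theta,v}$ with the slowly varying $v(y)=\theta^2(\eps^2+y^2/W^2)$. Choose a real $\varphi\in C_0^\infty(-1,1)$ with $\sum_{j\in\Z}\varphi(\cdot-j)^2=1$. Put $\varphi_j(y)=\varphi(W^{-1/2}y-j)$ and $u_j=\varphi_ju$. We assign an operator $\mathsf H_j$ to each $j$.

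If $\supp\varphi_j\subset[-2W,2W]$, let $\mathsf H_j=\mathsf H_{\theta,v}$, with $v$ frozen at a point of this support. On the support this changes the potential by at most $Cn^2W^{-1/2}$. By (K4), Lemma \ref{model} applies to $\mathsf H_j$.

Otherwise $\supp\varphi_j\subset\{|y|\ge W\}$. In this case let $\mathsf H_j=\mathsf H+\mathbf 1_{|y|<W}$, so that $\mathsf H_ju_j=\mathsf Hu_j$. Since $\theta\ge1/2$, the potential of $\mathsf H_j$ is at least $1/4$ for $|y|\le4W$. With \eqref{wall} and $K$ large, solutions of $\mathsf H_j$ satisfy $F''\ge\frac25F$. As $R\ge10Md$, the conclusion of Lemma \ref{model} holds for this $\mathsf H_j$ as well.

Put $f_j=\mathsf H_ju_j$. It consists of the commutator $[\mathsf H,\varphi_j]u$ and the error from freezing $v$. By \eqref{convex},
\[
\sum_j\norm{f_j}_{L^2(I\times\R)}^2\le\frac{Cn^4}W\int_I(F+F'')\le\frac{Cn^4\ell}W\max F .
\]
For the last step, note that $|F'|\le\max F$ on $I$, because $I$ has distance at least $1$ from the ends of the cell.

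Write $u_j=u_j'+u_j''$, where $\mathsf H_ju_j'=0$ and $u_j''$ vanishes on $\partial I\times\R$. The energy inequality and the Poincar\'e inequality in $x$ give $\norm{u_j''(0)}\le C\ell^2\norm{f_j}$. Apply the conclusion of Lemma \ref{model} to $u_j'$, square, and sum over $j$. The result is
\[
F(0)\le\Big(4\big(|p(c)|+5e^{-Md}\big)^2+Cn^4\ell^5W^{-1}\Big)\max F .
\]
It suffices to take $W\ge n^4\ell^5e^{2M_1d}$, since $M_1$ is the largest level.
\end{proof}

\subsection{The lower bound}
Let $c\in T$, and let $\EE$ be the sesquilinear form of $\mathsf H_{1,\eps^2}$ on $H^1((0,\ell)\times\R)$. Fix a function $f(y)$ with $\norm f=1$, $\hat f\ge0$ and $\supp\hat f\subset[-\eps,\eps]$. Let $u_0$ and $u_1$ be the solutions of $\mathsf H_{1,\eps^2}u=0$ with
\[
u_0(0)=f,\quad u_0(\ell)=0,\qquad u_1(0)=0,\quad u_1(\ell)=f .
\]

\begin{lem}\label{angle}
We have $\EE(u_0),\EE(u_1)\le2$ and $|\EE(u_0,u_1)|\ge e^{-Cnd}|p(c)|^{2n}$.
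\end{lem}

\begin{proof}
Solutions minimize the energy, so comparison with $(1-x)_+f$ and $(x-\ell+1)_+f$ gives the first claim.

For the second we use positivity on the Fourier side. By the choice of the signs $\varsigma_j$, the equation in each cell reads
\begin{align*}
&\Big(-\partial_x^2+(\eta-\sa)^2+\eps^2+\sum_j(2+c+c_j)w_j^2\Big)\hat u_0(x,\eta)\\
&\qquad\qquad=\frac14\sum_j|c-c_j|\,w_j^2\big(\hat u_0(x,\eta-\omega_j)+\hat u_0(x,\eta+\omega_j)\big).
\end{align*}
The operator on the left obeys the maximum principle on $(0,\ell)$. The form on the right is bounded by one quarter of the form on the left. So the Neumann series converges and has nonnegative terms, and $\hat u_0\ge0$.

Fix $|\eta|\le\eps$ outside a null set. For integers $0\le i\le\ell$, put
\[
\phi_i(x)=\hat u_0(x,\eta+\sa(i)),\qquad\Phi_i=\phi_i(i).
\]
Then $\Phi_0=\hat f(\eta)$. For $|x-i|\le2$ we have $|\eta+\sa(i)-\sa(x)|\le5$. So $-\phi_i''+C\phi_i\ge0$ there, with an absolute constant $C$. We follow $\Phi_i$ from left to right.

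Let $[i,i+1]$ be a zone with index $j$, so that $\sa(i+1)-\sa(i)=\pm\omega_j$. Comparison on $[i,i+2]$ gives $\phi_i\ge C^{-1}\Phi_i$ on the zone. On $[i-1,i+2]$ we have $-\phi_{i+1}''+C\phi_{i+1}\ge\frac14|c-c_j|w_j^2\phi_i$. Therefore
\[
\Phi_{i+1}\ge C^{-1}|c-c_j|\,\Phi_i .
\]

Next let $[i,i+l]$ be a maximal interval without zones. There $\sa$ is constant and $-\phi_i''+4\eps^2\phi_i\ge0$. Hence
\[
\phi_i(x)\ge\Phi_i\,\frac{\sinh2\eps(i+l-x)}{\sinh2\eps l}\ge\Phi_i\,\frac{i+l-x}l\,e^{-2\eps l}.
\]
If $i+l<\ell$, take $x=i+l-1$ and compare on $[i+l-1,i+l+1]$. This gives $\Phi_{i+l}\ge C^{-1}l^{-1}e^{-2\eps l}\Phi_i$. If $i+l=\ell$, then $\phi_i(\ell)=0$, and we get $-\phi_i'(\ell)\ge l^{-1}e^{-2\eps l}\Phi_i$.

Each index $j$ belongs to $2n$ zones. There are $2n+1$ intervals without zones. The sum of their lengths is at most $\ell=nd/\eps$. By \eqref{levels}, the product of their lengths is at most $\prod_i(3M_i^{4d})^3\le e^{Cnd}$. Multiplying the inequalities, we obtain
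\[
-\partial_x\hat u_0(\ell,\eta)\ge e^{-Cnd}|p(c)|^{2n}\hat f(\eta).
\]
Finally, $\EE(u_0,u_1)=\int\partial_x\hat u_0(\ell,\eta)\hat f(\eta)\,d\eta$ by Green's formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transparent}]
Let $\EE^\sharp$ be the form of $H^\sharp$ on the $H^1$ functions in $(0,\ell)\times(-4W,4W)$ that vanish for $|y|=4W$. Extending such functions by zero, we have $\EE\le\EE^\sharp$. Let $\mathcal S_0$ be the subspace of solutions of $H^\sharp u=0$ that vanish at $x=\ell$, and $\mathcal S_1$ the subspace of those that vanish at $x=0$. Both are $\EE^\sharp$-orthogonal to $H_0^1$. Put
\[
\Theta=\sup\big\{|\EE^\sharp(v_0,v_1)|:\ v_i\in\mathcal S_i,\ \EE^\sharp(v_i)\le1\big\}\le1 .
\]

\smallskip\noindent\emph{Step 1. We have $\Theta\ge e^{-Cnd}|p(c)|^{2n}$.}
Let $\delta>0$. The poles lie in a discrete set that does not depend on $W$ or $\rho$, and points of the plane have zero $H^1$ capacity. So there are $\tilde u_0,\tilde u_1\in C_0^\infty([0,\ell]\times\R)$ that vanish near this set, with
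\[
\tilde u_0(\ell)=\tilde u_1(0)=0,\qquad\EE(\tilde u_i-u_i)\le\delta^2 .
\]
As $u_i$ depends continuously on $c$, finitely many such pairs serve for all $c\in T$. For $W$ large and $\rho$ small, they are supported in $\{\zeta=0\}$, and $\norm{y\tilde u_i}\le\delta W$.

Write $\tilde u_i=u_i^\sharp+e_i$, with $u_i^\sharp\in\mathcal S_i$ and $e_i\in H_0^1$. Since $\EE(u_i,e_i)=0$,
\[
\EE^\sharp(e_i)=\EE^\sharp(\tilde u_i,e_i)=\EE(\tilde u_i-u_i,e_i)+W^{-2}(y\tilde u_i,ye_i)\le2\delta\,\EE^\sharp(e_i)^{1/2}.
\]
Therefore $\EE^\sharp(u_i^\sharp,u_j^\sharp)=\EE(u_i,u_j)+O(\delta)$, uniformly in $Y$. Since $\min_T|p|>0$, the claim follows from Lemma \ref{angle} when $\delta$ is small.

\smallskip\noindent\emph{Step 2. The supremum is attained.}
Let $v_i\in\mathcal S_i$. The functions $xv_0$ and $(\ell-x)v_1$ lie in $H_0^1$, so
\[
\ell\,\EE^\sharp(v_0,v_1)=\EE^\sharp(v_0,xv_1)-\EE^\sharp(xv_0,v_1)=(\partial_xv_0,v_1)-(v_0,\partial_xv_1).
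\]
By Rellich's theorem this is weakly continuous on bounded sets. Thus there are unit vectors $v_i\in\mathcal S_i$ with $\EE^\sharp(v_0,v_1)=-\Theta$. By extremality, the orthogonal projection of $v_1$ to $\mathcal S_0$ is $-\Theta v_0$, and that of $v_0$ to $\mathcal S_1$ is $-\Theta v_1$.

\smallskip\noindent\emph{Step 3. Reflection.}
The operator $H^\sharp$ commutes with the reflection in each line $x=j\ell$, $j\in\Z$. For $|x-j\ell|\le\ell$ put
\[
U_j(x)=v_0(|x-j\ell|)\quad(j\text{ even}),\qquad U_j(x)=v_1(\ell-|x-j\ell|)\quad(j\text{ odd}),
\]
and put $U_j=0$ elsewhere. Define $\kappa\ge0$ by $\cosh\kappa=1/\Theta$, and let $u=\sum_je^{\kappa j}U_j$. Then $u(0)=v_0(0)\ne0$ and $u(x+2\ell)=e^{2\kappa}u(x)$. By Step 1, $\kappa\le\log(2/\Theta)\le Cnd(1+s_n(c))$.

It remains to check the equation. Let $\varphi$ be a test function supported in $|x|<\ell$. On $(0,\ell)$, the functions $\varphi(x)$ and $\varphi(-x)$ agree modulo $H_0^1$ with one and the same element $\varphi_0\in\mathcal S_0$. Hence
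\begin{align*}
(H^\sharp u,\varphi)&=\EE^\sharp(v_0+e^\kappa v_1,\varphi_0)+\EE^\sharp(v_0+e^{-\kappa}v_1,\varphi_0)\\
&=2(1-\Theta\cosh\kappa)\,\EE^\sharp(v_0,\varphi_0)=0 .
\end{align*}
The same computation applies in $|x-j\ell|<\ell$ for every $j$, with $v_0$ and $v_1$ exchanged when $j$ is odd.
\end{proof}

\section*{Appendix}

\subsection*{Notation}
We write $D=-i\partial$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Unmarked norms and inner products are those of $L^2$, and $\EE(u)=\EE(u,u)$. For a function $u(x,y)$, the symbol $u(x)$ means $u(x,\cdot)\in L^2(\R)$. From Section \ref{construction} through Section \ref{cells}, the letter $C$ denotes absolute constants.

\subsection*{Two counting lemmas}
\begin{lem}\label{diophantine}
For integers $M\ge200$ and $d\ge1$, there is $\omega\in[1,2]^d$ satisfying \eqref{D} with $\gamma=M^{-2d}$.
\end{lem}

\begin{proof}
The number of nonzero $\sigma'\in\Z^d$ with $\sum|\sigma'_j|\le10Md$ is at most $2^d\binom{11Md}d\le(60M)^d$. For each of them, the set of $\omega\in[1,2]^d$ with $|\sigma'\cdot\omega|<\gamma$ has measure at most $2\gamma$. Since $2\gamma(60M)^d<1$, some $\omega$ avoids all these sets. If $k\le7M$, then \eqref{D} follows by taking $\sigma'=\sigma-(k,\dots,k)$, which is nonzero. If $k>7M$, then $k\bar\omega>7Md$, while $|\sigma\cdot\omega|\le6Md$.
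\end{proof}

The next argument is a standard random construction; compare \cite{AR94}.

\begin{lem}\label{bias}
For $N\ge2$ and $J=\lceil128\log(64N)\rceil$, there are integers $m_1,\dots,m_J\in[1,N]$ satisfying \eqref{B}.
\end{lem}

\begin{proof}
Choose the $m_i$ independently and uniformly, and put $S(\theta)=J^{-1}\sum_i\cos2\pi m_i\theta$. For $\theta\in[\frac1N,1-\frac1N]$, the expectation of $S(\theta)$ is at most $(N\sin\pi\theta)^{-1}\le\frac12$. By Hoeffding's inequality, $S(\theta)>\frac58$ with probability at most $e^{-J/128}$. The interval contains fewer than $64N$ multiples of $\frac1{64N}$, so for some choice $S\le\frac58$ at all of them. Since $|S'|\le2\pi N$, we get $S\le\frac34$ on the whole interval. If \eqref{B} failed, then $S(\theta)\ge\frac9{10}\cos\frac\pi{10}-\frac1{10}>\frac34$.
\end{proof}

\subsection*{Polar sets}
For a measure $\sigma$ we write $U^\sigma(c)=\int\log|c-z|\,d\sigma(z)$. We use the following classical facts; see \cite{Ran95,ST97}.
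\begin{itemize}
\item (Brelot--Cartan) Let a sequence of subharmonic functions on a domain be uniformly bounded above. The upper semicontinuous regularization of its upper limit is subharmonic or $\equiv-\infty$, and equals that upper limit outside a polar set.
\item (Balayage) Let $\sigma$ be a finite positive measure supported in a fixed bounded set. There is a measure on $[0,1]$ of the same mass whose potential differs from $U^\sigma$ on $[0,1]$ by a constant. This constant is bounded by a fixed multiple of the mass.
\item (Fekete) Given a nonempty compact polar set and $\eps>0$, there is a nonconstant monic polynomial $p$, with zeros in that set, such that $|p|\le\eps^{\deg p}$ on it.
\item (Deny \cite{Den47}) A bounded polar $G_\delta$ set is exactly the $-\infty$ set of a subharmonic function on $\mathbb C$.
\end{itemize}

\begin{lem}\label{subharmonic}
Let $\DD\supset[0,1]$ be a domain in $\mathbb C$. Let $g_n\le0$ be subharmonic in $\DD$ (possibly $\equiv-\infty$), with $e^{g_n}$ continuous. If the set $E=\{c\in[0,1]:g_n(c)\to-\infty\}$ is not all of $[0,1]$, then it is polar and has the form \eqref{E}.
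\end{lem}

\begin{proof}
Let $c_0\in[0,1]\setminus E$. The function $\limsup g_n$ is finite at $c_0$ and equals $-\infty$ on $E$. So $E$ is polar by the Brelot--Cartan theorem.

For each $n$ choose $n'\ge n$ with $g_{n'}(c_0)\ge-C$, and replace $g_n$ by $\max(g_n,g_{n'},-n)$. This does not change $E$. Now $g_n$ is continuous, $g_n\le0$ and $g_n(c_0)\ge-C$, so the sequence is bounded in $L^1_{\rm loc}(\DD)$. By the Riesz decomposition, near $[0,1]$ the function $g_n$ is the potential of a measure of bounded mass plus a harmonic function, which is bounded uniformly in $n$. Sweep this measure onto $[0,1]$. Then add a multiple of the arcsine measure, whose potential is constant on $[0,1]$, to make the mass equal to a fixed number $C_0$. After dividing by $C_0$, we have probability measures $\sigma_n$ on $[0,1]$ whose potentials are continuous on $[0,1]$ and satisfy
\[
U^{\sigma_n}=g_n/C_0+O(1)\quad\text{on }[0,1],\text{ uniformly in }n .
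\]

Fix $n$ and $c\in[0,1]$. Let $p$ be the monic polynomial whose zeros are the first $d$ terms of a sequence of independent samples from $\sigma_n$. Almost surely, the empirical measures converge weakly to $\sigma_n$ as $d\to\infty$. The kernel is upper semicontinuous and $U^{\sigma_n}$ is continuous, so for large $d$ we have $d^{-1}\log|p|\le U^{\sigma_n}+1$ on $[0,1]$. By the law of large numbers, for large $d$ we also have $d^{-1}\log|p|>U^{\sigma_n}-1$ at $c$, and hence near $c$.

By compactness, there are finitely many polynomials that all satisfy the upper bound, and such that at each point of $[0,1]$ one of them satisfies the lower bound. Listing these for $n=1,2,\dots$ gives \eqref{E}.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{main}]
If $E$ is a polar $G_\delta$, write $E=\{g=-\infty\}$ by Deny's theorem. The standard mollifications of $g$ are continuous and subharmonic, and they decrease to $g$. After subtracting a constant, Lemma \ref{subharmonic} applies to them in a disc.

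Now let $E$ be the union of an increasing sequence of compact polar sets $E_j$. For each $j$, cover $[0,1]\setminus E_j$ by countably many compact intervals $I$ of length at most $\frac12$. We choose them with relatively open neighborhoods $I^+\subset[0,1]\setminus E_j$ such that each point lies in only finitely many $I^+$. Arrange the intervals for all $j$ in one sequence $I_n$. A point outside $E$ lies in infinitely many $I_n$. A point of $E$ lies in only finitely many $I_n^+$, and so it lies in the compact polar set $E_n'=E_n\setminus I_n^+$ for all large $n$.

Choose $c_*\in\{0,1\}$ with $\dist(c_*,I_n)\ge\frac14$. If $E_n'$ is empty, take $p_n(c)=c-c_*$. Otherwise choose an integer $k\ge1$ with $\dist(E_n',I_n)\ge e^{-k}$. By Fekete's theorem there is a monic $p$ of some degree $d$, with zeros in $E_n'$, such that $|p|\le e^{-n(k+1)d}$ on $E_n'$. Put $p_n(c)=p(c)(c-c_*)^{kd}$. Then $|p_n|^{1/\deg p_n}$ is at most $e^{-n}$ on $E_n'$ and at least $\frac1{4e}$ on $I_n$. This gives \eqref{E}.
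\end{proof}

\end{document}
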